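\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{Claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title[Section Problem for surface bundles over surfaces]
{\bf The Section Problem for surface bundles over surfaces is unsolvable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A surface bundle over a surface has a section exactly when one
quadratic equation, twisted by the monodromy, has a solution in the
fundamental group of the fiber. We show that no algorithm decides
this, over any fixed base of genus at least two. The same proof shows
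that a single twisted quadratic equation in four variables is
undecidable over a free group.
\end{abstract}

\maketitle

\section{\large Introduction}

Let $\Gamma$ be a finitely generated group. A {\em twisted equation}
over $\Gamma$ is an expression
\[
c_0\,\theta_1(z_1)^{\pm1}\,c_1\cdots\theta_n(z_n)^{\pm1}\,c_n=1,
\]
where $c_i\in\Gamma$, $\theta_i\in\Aut(\Gamma)$, and the $z_i$ are
variables, not necessarily distinct. It is {\em quadratic} if each
variable occurs exactly twice. When every $\theta_i$ is the identity
we have an ordinary equation. Deciding whether a finite system of
ordinary equations has a solution is the {\em Equation Problem}.

The Equation Problem was solved for free groups by Makanin
\cite{Mak}, for torsion free hyperbolic groups by Rips and Sela
\cite{RS}, and for all hyperbolic groups by Dahmani and Guirardel
\cite{DG}. Liang \cite{Lia} solved it for central extensions of
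hyperbolic groups, with a view to maps between Seifert fibered spaces.
Quadratic equations are the most tractable kind. Over free groups they
were solved before Makanin's theorem, by elementary methods
\cite{CE,Cul}.

Twisted equations appear as soon as an extension is not central.
Makanin asked whether they can be decided over free groups
\cite[Problem 10.26]{Kou}. The answer is positive for the quadratic
equation $x^{-1}a\theta(x)=b$, by Bogopolski, Martino, Maslakova and
Ventura \cite{BMMV}. It is also positive when the $\theta_i$ generate
a finite subgroup of $\Out(\Gamma)$ \cite{DG}. On the other side,
Miller \cite{Mil} found free-by-free groups with unsolvable conjugacy
problem; see \cite{GL} and the introduction of \cite{CGL} for recent
groups with unsolvable Equation Problem. In Miller's examples the
unknown has to find a suitable automorphism in an infinite group. In a
twisted equation all the automorphisms are given in advance.

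The basic twisted quadratic equation has a topological meaning. Let
$X\to B$ be a bundle whose base $B$ and fiber $S$ are closed oriented
surfaces of genus at least two. The bundle is determined by its
monodromy $\pi_1(B)\to\Out(\pi_1(S))$, so it is specified by finitely
many automorphisms of $\pi_1(S)$. It has a continuous section if and
only if
\[
1\to\pi_1(S)\to\pi_1(X)\to\pi_1(B)\to1
\]
splits, and splitting is one twisted quadratic equation over
$\pi_1(S)$. The {\em Section Problem} asks for an algorithm which,
given the monodromy, decides whether a section exists. For circle
bundles over $B$ the Euler number answers the question, and Liang's
theorem decides every other equation in $\pi_1(X)$ as well. We prove
that for surface bundles even this first equation cannot be decided.

\begin{theorem}\label{Main}
For every $h\geq2$ there is $g\geq2$ such that no algorithm decides
whether an oriented bundle with closed fiber of genus $g$ over the
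closed oriented surface of genus $h$ has a section.
\end{theorem}

The proof also works for fibers with boundary. For $h=2$ it shows
that the answer to Makanin's question is negative already for one
quadratic equation of a fixed shape.

\begin{theorem}\label{Quadratic}
There is a finitely generated free group $\Gamma$ for which no
algorithm decides, given $\theta_1,\dots,\theta_8\in\Aut(\Gamma)$ and
$c\in\Gamma$, whether
\[
\theta_1(x_1)\theta_2(y_1)\theta_3(x_1)^{-1}\theta_4(y_1)^{-1}
\theta_5(x_2)\theta_6(y_2)\theta_7(x_2)^{-1}\theta_8(y_2)^{-1}=c
\]
has a solution in $\Gamma$. The same holds for some closed surface
group.
\end{theorem}

Surface bundles over surfaces without sections are given by Hillman
\cite{Hil}, following an idea of Endo, and by Li, Litt, Salter and
Srinivasan \cite{LLSS}. The latter authors use cohomological
obstructions which survive profinite completion, and relate them to
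Grothendieck's section conjecture. Theorem \ref{Main} shows that no
computable list of obstructions can be complete. In particular the
profinite obstruction is not complete.

\begin{corollary}\label{Profinite}
Over every closed oriented surface $B$ of genus at least two there is
a surface bundle $X\to B$ which has no section, although the map of
profinite completions $\widehat{\pi_1(X)}\to\widehat{\pi_1(B)}$
splits.
\end{corollary}

The genus $g$ in Theorem \ref{Main} is large and depends on $h$. Our
method says nothing about fibers of small genus or about bundles over
the torus. The source of undecidability is Mihailova's subgroup of
$F\times F$ \cite{Mih}, which also underlies Miller's examples, and
which Liberman and Teicher \cite{LT} applied to braid monodromy. The
use of finite monodromy to restrict sections goes back to the examples
in \cite{Hil}. The work here is to make a section choose an arbitrary
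element of Mihailova's subgroup, and to test that element.

Section \ref{P} contains background and an outline of the argument.
Section \ref{tools} constructs our two tools, the testing bundles and
the spelling curves. Section \ref{proof} combines them and proves the
three results above.

\section{\large Preliminaries}\label{P}

\begin{convention}
Throughout, $B$ is a closed oriented surface of genus $h\geq2$ with a
base point, and $\Pi=\pi_1(B)$. We write $[x,y]=xyx^{-1}y^{-1}$. An
element of $\Pi$ is {\em simple} if it is freely homotopic to a
nonseparating simple closed curve.
\end{convention}

We use the following classical facts; see \cite{FM}. Every
automorphism of $\Pi$ is induced by a diffeomorphism of $B$ fixing the
base point, and the simple elements form one $\Aut(\Pi)$-orbit. An
essential simple closed curve is not a proper power in $\Pi$. A
connected subsurface with essential boundary curves is
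$\pi_1$-injective. Finally $\Pi$ is Hopfian: its surjective
endomorphisms are automorphisms.

\subsection{Sections and twisted equations}\label{equation}
Let $X\to B$ be a bundle whose fiber $S$ is a compact connected
orientable surface with $\chi(S)<0$, possibly with boundary. Put
$\Gamma=\pi_1(S)$ and $E=\pi_1(X)$. Since $B$ and $X$ are aspherical,
a splitting of $E\to\Pi$ is induced by a section up to homotopy, and
homotopy lifting turns this into a section.

Let $a_i,b_i$ be standard generators of $\Pi$, and let
$\xi_i,\eta_i\in\Aut(\Gamma)$ represent their monodromies. Choose
lifts $\tilde a_i,\tilde b_i\in E$ which act on $\Gamma$ by
$\xi_i,\eta_i$. A section exists if and only if
\begin{equation}\label{split}
\prod_{i=1}^{h}[x_i\tilde a_i,\,y_i\tilde b_i]=1
\end{equation}
has a solution with $x_i,y_i\in\Gamma$. Omitting the index, we have
\[
[x\tilde a,y\tilde b]=x\cdot\xi(y)\cdot(\xi\eta\xi^{-1})(x)^{-1}\cdot
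[\xi,\eta](y)^{-1}\cdot[\tilde a,\tilde b].
\]
Moving all the $[\tilde a_i,\tilde b_i]$ to the right makes
\eqref{split} a twisted quadratic equation over $\Gamma$. Its only
constant is $\prod[\tilde a_i,\tilde b_i]$. As $\Gamma$ has trivial
center, this is the unique element of $\Gamma$ which induces the
automorphism $\prod[\xi_i,\eta_i]$, and it can be found by search. So
the equation is computable from the monodromy. For $h=2$ it has the
shape displayed in Theorem \ref{Quadratic}.

\subsection{Idea of the proof of Theorem \ref{Main}}
We start from a bundle whose sections are homotopy equivalences of
$B$.

\begin{definition}
A normal subgroup $\Pi'\leq\Pi$ of finite index is {\em admissible} if
there are two classes in $H^1(B;\Z/2)$ which vanish on $\Pi'$ and have
nonzero cup product.
\end{definition}

Let $\Pi'$ be admissible, let $B'\to B$ be the corresponding based
cover, and let $K=\Pi/\Pi'$ be its deck group. Put
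\[
Z=(B'\times B')/K,
\]
where $K$ acts diagonally. The two coordinates give maps
$p,q:Z\to B$. We regard $Z$ as a bundle with fiber $B'$ by means of
$p$.

\begin{lemma}\label{rigid}
If $\sigma$ is a section of $p:Z\to B$, then $q\sigma:B\to B$ has
nonzero degree and induces an isomorphism of fundamental groups.
\end{lemma}

\begin{proof}
Since $K$ acts freely, $\sigma$ sends the class of $x\in B'$ to the
class of $(x,f'(x))$ for a unique map $f':B'\to B'$. This map is
$K$-equivariant and covers $f=q\sigma$. Hence $f^*$ fixes every class
in $H^1(B;\Z/2)$ which vanishes on $\Pi'$. It fixes a nonzero cup
product, so $f$ has odd degree.

The image of $f_*$ therefore has finite index $d$ in $\Pi$. It is the
group of a surface of genus $d(h-1)+1$ and is generated by $2h$
elements. So $d=1$, and $f_*$ is an isomorphism because $\Pi$ is
Hopfian.
\end{proof}

Let $\Aut_K(\Pi)$ be the group of automorphisms which preserve $\Pi'$
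and induce the identity on $K$. It stabilizes a point of the finite
set $\mathrm{Hom}(\Pi,K)$, so it has finite index in $\Aut(\Pi)$. Each
of its elements gives a section of $Z$, namely the graph of an
equivariant diffeomorphism of $B'$. Thus the choice of a section is
the choice of a mapping class of $B$.

Fix a simple closed curve $\gamma$ in $B$. A section crosses the
hypersurface $q^{-1}(\gamma)$ over a curve $c$, the preimage of
$\gamma$ under the chosen mapping class. We will cut $Z$ along this
hypersurface and insert a bundle over $B'$ with a prescribed monodromy
$\varphi:\Pi'\to F\times F$, where $F$ is free. The inserted bundle
lets a section pass only if $\varphi(c)$ lies in one fixed conjugacy
class. We will also arrange that $\varphi(c)$ runs through the whole
image of $\varphi$ as $c$ runs through simple curves. Deciding whether
sections exist then decides whether a finitely generated subgroup of
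$F\times F$ meets that conjugacy class.

\subsection{Subgroups of $F\times F$}\label{products}
Fix a group
\[
L=\langle x_1,\dots,x_d\mid r_1,\dots,r_l\rangle
\]
with unsolvable word problem, which exists by the theorem of Novikov
and Boone. Let $F$ be the free group with basis $u,x_1,\dots,x_d$. For
a word $w$ in the $x_i$, let $H_w\leq F\times F$ be generated by the
$k=d+l+2$ elements
\begin{equation}\label{generators}
(x_i,x_i),\qquad(1,r_j),\qquad(u,w),\qquad(1,u).
\end{equation}
The next lemma is a variant of Mihailova's construction \cite{Mih}.

\begin{lemma}\label{Mihailova}
If $w=1$ in $L$, then $(u,u)\in H_w$. If $H_w$ contains a conjugate of
$(u,u)$ in $F\times F$, then $w=1$ in $L$.
\end{lemma}

\begin{proof}
If $w=1$ in $L$, then $(1,w)$ is a product of conjugates of the
$(1,r_j)^{\pm1}$ by words in the $(x_i,x_i)$. So
$(u,u)=(u,w)(1,w)^{-1}(1,u)\in H_w$.

Define $\rho_1,\rho_2:F\to L$ by sending each $x_i$ to itself, with
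$\rho_1(u)=w$ and $\rho_2(u)=1$. The equality
$\rho_1(y_1)=\rho_2(y_2)$ holds for the generators \eqref{generators},
hence for all $(y_1,y_2)\in H_w$. If $y_1$ and $y_2$ are conjugate to
$u$, it says that a conjugate of $w$ is trivial in $L$.
\end{proof}

\section{\large Testing Bundles and Spelling Curves}\label{tools}

\subsection{Testing bundles}
Let $m=d+1\geq2$. Let $\Sigma\subset\mathbb{C}$ be the closed unit
disc with $m$ open round discs removed, whose closures are disjoint
and lie in $\{|z|<1/2\}$. The outer boundary circle $S^1$, oriented
counterclockwise, represents a member of a basis of $\pi_1(\Sigma)$.
We choose an interior base point and identify $\pi_1(\Sigma)$ with $F$
so that $S^1$ is freely homotopic to $u$. Let $\widehat\Sigma$ be
obtained by gluing a one-holed torus, called a {\em cap}, to each of
the other $m$ boundary circles.

Let $\Phi$ be a smooth map from $B'$ to the interior of $\Sigma$.
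Choose $0<\epsilon<1/4$ smaller than the distance from $\Phi(B')$ to
$\partial\Sigma$.

\begin{definition}
The {\em testing bundle} $Y(\Phi)\to B'$ is obtained from
$B'\times\widehat\Sigma$ by deleting the points $(x,z)$ with
$z\in\Sigma$ and $|z-\Phi(x)|<\epsilon$. Its two boundary components
are parametrized by the maps $e_0,e_1:B'\times S^1\to Y(\Phi)$,
\[
e_0(x,\zeta)=(x,\zeta),\qquad e_1(x,\zeta)=(x,\Phi(x)+\epsilon\zeta).
\]
\end{definition}

The fiber has genus $m$ and two boundary circles. The monodromy along
a loop $c$ is the classical disc-pushing map: it drags the deleted
disc around $\Phi(c)$ without rotating it.

\begin{lemma}\label{collapse}
There is a map $Y(\Phi)\to B'\times S^1\times[0,1]$ over $B'$ which
sends $e_j(x,\zeta)$ to $(x,\zeta,j)$ for $j=0,1$.
\end{lemma}

\begin{proof}
Map each cap to the disc that it replaces, by the identity on the
boundary. This maps $Y(\Phi)$ to
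\[
\{(x,z)\in B'\times\mathbb{C}\ \mid\ |z|\leq1,\ |z-\Phi(x)|\geq\epsilon\}.
\]
The formula
$(x,\zeta,r)\mapsto\big(x,(1-r)\zeta+r(\Phi(x)+\epsilon\zeta)\big)$
defines a homeomorphism from $B'\times S^1\times[0,1]$ onto this set.
Indeed, for fixed $x$ the circles $r=\text{const}$ are strictly
nested, since $|\Phi(x)|+\epsilon<1$. Compose with the inverse
homeomorphism.
\end{proof}

We call this map the {\em collapse}. The next two lemmas describe the
annuli which cross a testing bundle while winding once around $S^1$.

\begin{lemma}\label{test}
Let $c\in\Pi'$, and let $\ell$ be a loop in $B'\times S^1$ which
represents $c$ in the first factor and has degree $1$ in the second.
If $e_0\ell$ and $e_1\ell$ are freely homotopic in $Y(\Phi)$, then
$\Phi_*(c)$ is conjugate to $u$ in $F$.
\end{lemma}

\begin{proof}
Project to $\widehat\Sigma$. The loop $e_0\ell$ becomes $u$. The loop
$e_1\ell$ becomes a loop homotopic to $\Phi(c)$, as one sees by
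shrinking $\epsilon$ to $0$. So $\Phi_*(c)=yuy^{-1}$ for some
$y\in\pi_1(\widehat\Sigma)$.

Consider the Bass--Serre tree of the decomposition of $\widehat\Sigma$
into $\Sigma$ and the caps. Since $m\geq2$, the class of $u$ in
$H_1(\Sigma)$ is not a multiple of the class of an inner boundary
circle. So $u$ fixes no edge at the vertex with stabilizer $F$, and
this vertex is its only fixed point. The element $yuy^{-1}\in F$ also
fixes this vertex. Hence $y$ fixes it, and $y\in F$.
\end{proof}

\begin{lemma}\label{pass}
Let $\iota:S^1\times[0,1]\to B'$ satisfy
$\Phi(\iota(\zeta,r))=\frac34\zeta$. Then $\iota$ has a lift
$\tilde\iota$ to $Y(\Phi)$ which misses the caps and satisfies
$\tilde\iota(\zeta,j)=e_j(\iota(\zeta,j),\zeta)$ for $j=0,1$.
\end{lemma}

\begin{proof}
Take $\tilde\iota(\zeta,r)=\big(\iota(\zeta,r),\
(1-r+r(\frac34+\epsilon))\zeta\big)$.
\end{proof}

\subsection{Spelling curves}
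We now show that simple curves can spell every word in a free group of
any given rank. Passing to a finite cover makes this possible even in
genus two.

\begin{proposition}\label{spell}
Let $\Lambda$ be a free group of finite rank $k$. There are an
admissible subgroup $\Pi'\leq\Pi$ and a homomorphism
$\lambda:\Pi'\to\Lambda$ such that every element of $\Lambda$ equals
$\lambda(c)$ for some $c\in\Pi'$ which is a simple element of $\Pi$.
\end{proposition}

\begin{proof}
Suppose first that $h=2$, and write
\[
\Pi=\langle a,b,s,t\mid[a,b][s,t]=1\rangle
=\langle a,b,s,t\mid tst^{-1}=[a,b]s\rangle.
\]
Define $f_1$ and $f_2$ on the generators as follows, where
$\delta=[a,b]$:
\[
\begin{array}{c|cccc}
 &a&b&s&t\\ \hline
f_1&a&s^{-1}b&asa^{-1}&as^{-1}a^{-1}ta^{-1}\\
f_2&a&b&\delta s\delta^{-1}&\delta ts^{-2}\delta^{-1}
\end{array}
\]
The substitution $f_1$ conjugates both sides of $tst^{-1}=[a,b]s$ by
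$as^{-1}a^{-1}$. The substitution $f_2$ conjugates both sides of
$[t,s]=\delta$ by $\delta$. So both are endomorphisms of $\Pi$. They
are visibly surjective, hence automorphisms. Both preserve the
conjugacy class of $s$.

Let $G$ be free on $\alpha,\beta$, and put $\kappa=[\alpha,\beta]$.
Let $W=(G\times G)\rtimes\langle\tau\rangle$, where $\tau$ has order
two and exchanges the factors. For $v\in G$ define $\psi_v:\Pi\to W$
by
\[
\psi_v(a)=(\alpha,\beta),\quad\psi_v(b)=(\beta,\alpha),\quad
\psi_v(s)=(1,\kappa),\quad\psi_v(t)=(1,v)\tau.
\]
This is a homomorphism, since $tst^{-1}$ and $[a,b]s$ both go to
$(\kappa,1)$. Write $\psi\sim\psi'$ if two homomorphisms to $W$ are
conjugate by an element of $G\times G$.

\begin{Claim}\label{moves}
For all $v\in G$ we have
$\psi_vf_1\sim\psi_{(\beta\kappa)^{-1}v\alpha^{-1}}$ and
$\psi_vf_2=\psi_{\kappa^{-1}v\kappa^{-1}}$.
\end{Claim}

\begin{proof}
The homomorphism $\psi_vf_1$ sends $a,b,s,t$ to
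\[
(\alpha,\beta),\quad(\beta,\beta\alpha\beta^{-1}),\quad
(1,\beta\kappa\beta^{-1}),\quad
(\beta^{-1},\beta\kappa^{-1}\beta^{-1}v\alpha^{-1})\tau.
\]
These are the values of $(1,\beta)\psi_{v'}(1,\beta)^{-1}$ for
$v'=\kappa^{-1}\beta^{-1}v\alpha^{-1}$. Next,
$\psi_v(\delta)=(\kappa,\kappa^{-1})$. So $\psi_vf_2$ agrees with
$\psi_v$ on $a,b,s$, and it sends $t$ to
\[
(\kappa,\kappa^{-1})\,(\kappa^{-2},v)\tau\,(\kappa^{-1},\kappa)
=(1,\kappa^{-1}v\kappa^{-1})\tau.\qedhere
\]
\end{proof}

The two changes of $v$ in Claim \ref{moves} are bijections of $G$, and
$f_1^{-1},f_2^{-1}$ induce their inverses. Starting from $v=1$ and
iterating, we obtain:
\begin{itemize}
\item[$(*)$] For every $y\in\langle\alpha,\kappa\rangle$ there are
$x\in\langle\beta,\kappa\rangle$ and $f\in\langle f_1,f_2\rangle$ such
that $\psi_1f\sim\psi_{xy}$.
\end{itemize}

Let $G'\leq G$ consist of the words whose exponent sum in $\alpha$ is
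divisible by $k+2$. It has a basis consisting of $\alpha^{k+2}$ and
$\beta_i=\alpha^i\beta\alpha^{-i}$ for $0\leq i\leq k+1$. Put
$\kappa_i=\alpha^i\kappa\alpha^{-i}=\beta_{i+1}\beta_i^{-1}$. Then
\[
\alpha^{k+2},\ \beta,\ \kappa,\ \kappa_1,\dots,\kappa_k
\]
is also a basis of $G'$. Let $\lambda_0:G'\to\Lambda$ kill the first
three elements and send $\kappa_1,\dots,\kappa_k$ to a basis of
$\Lambda$.

Let $\Pi'$ consist of the elements of $\psi_1^{-1}(G'\times G')$ with
even exponent sums in $a$ and in $b$. Since $G'\times G'$ is normal of
finite index in $W$, the subgroup $\Pi'$ is normal of finite index in
$\Pi$. The exponent sums in $a$ and $b$ have nonzero cup product
modulo $2$, so $\Pi'$ is admissible. Let $\lambda:\Pi'\to\Lambda$ be
the first coordinate of $\psi_1$ followed by $\lambda_0$.

Given $e\in\Lambda$, choose $y\in\langle\kappa_1,\dots,\kappa_k\rangle$
with $\lambda_0(y)=e$. Take $x$ and $f$ from $(*)$ and put $v=xy$.
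Then $v\in G'$ and $\lambda_0(v)=e$. The element $st^2$ is simple,
since it is the image of $s$ under the automorphism $s\mapsto st^2$
fixing $a,b,t$. So $f(st^2)$ is simple. We have
$\psi_v(st^2)=(v,\kappa v)$, hence
\[
\psi_1(f(st^2))=(g_1vg_1^{-1},\ g_2\kappa vg_2^{-1})
\]
for some $g_1,g_2\in G$. This lies in $G'\times G'$. The exponent sums
of $f(s)f(t)^2$ in $a$ and $b$ are even, because $f(s)$ is conjugate
to $s$. Thus $f(st^2)\in\Pi'$. The first coordinate of $\psi_1$ maps
$\langle a,b\rangle$ onto $G$. So a conjugate $c$ of $f(st^2)$ has
first coordinate exactly $v$. Then $c\in\Pi'$ is simple and
$\lambda(c)=e$.

If $h>2$, collapse to a point a subsurface of genus $h-2$ with one
boundary circle. This is a degree one map onto a surface of genus two,
and we pull back $\Pi'$ and $\lambda$ along it. The pulled back
subgroup is admissible. A nonseparating simple closed curve in the
target can be moved off the collapsed point, and then its preimage is
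a nonseparating simple closed curve. As the map is surjective on
fundamental groups, every simple element of the target is the image of
a simple element.
\end{proof}

\section{\large Proof of Theorem \ref{Main}}\label{proof}

Let $\Pi'$ be admissible, let $\gamma\in\Pi'$ be a simple element of
$\Pi$, and let $\varphi=(\varphi_1,\varphi_2):\Pi'\to F\times F$ be a
homomorphism. We construct a bundle $X=X(\gamma,\varphi)$ over $B$.

Let $N=S^1\times[0,2]$ be an embedded annulus in $B$ whose oriented
core is freely homotopic to $\gamma$. Since $\gamma\in\Pi'$ and $\Pi'$
is normal, the preimage of $N$ in $B'$ consists of $|K|$ copies of
$N$, permuted freely by $K$. Choose a copy $N'$ whose core is freely
homotopic in $B'$ to $\gamma\in\pi_1(B')$. Every point of
$q^{-1}(N)\subset Z$ has a unique representative in $B'\times N'$, so
\[
q^{-1}(N)=B'\times S^1\times[0,2].
\]
For $i=1,2$ choose a smooth map $\Phi_i$ from $B'$ to the interior of
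$\Sigma$ inducing $\varphi_i$. Replace $B'\times S^1\times[i-1,i]$ by
$Y(\Phi_i)$, attached so that $e_j(x,\zeta)$ takes the place of
$(x,\zeta,i-1+j)$. Call the result $X$, and put
$Y=Y(\Phi_1)\cup Y(\Phi_2)\subset X$.

The projection $p$ extends over $Y$ as the composite $Y\to B'\to B$.
This makes $p:X\to B$ an oriented surface bundle. Its fiber is $B'$
with $2m$ handles added in each of the $|K|$ annuli, so it has genus
\[
g=|K|(h-1+2m)+1.
\]
Deleting the interiors of all caps gives a subbundle
$X^\circ(\gamma,\varphi)$, whose fiber is connected and has nonempty
boundary. A homotopy of the $\Phi_i$, or a change of $\epsilon$,
produces bundles over $B\times[0,1]$. So these choices do not affect
either bundle up to isomorphism. The collapses of Lemma \ref{collapse},
extended by the identity, give a map $\pi:X\to Z$ over $B$. Put
\[
\omega=q\pi:X\to B.
\]
It maps $Y$ into $N$, the two components of $\partial Y$ to the two
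components of $\partial N$, and $X\setminus Y$ into $B\setminus N$.

\begin{lemma}\label{computable}
For fixed $\Pi'$ and $\gamma$, the monodromies of $X(\gamma,\varphi)$
and $X^\circ(\gamma,\varphi)$ are computable from the values of
$\varphi$ on generators of $\Pi'$.
\end{lemma}

\begin{proof}
Fix a tree in $B'$ containing all points over the base point of $B$.
Choose each $\Phi_i$ to send this tree to the base point of $\Sigma$.
The fiber over the base point of $B$ is then a fixed surface with a
fixed action of $K$. A standard generator of $\Pi$ lifts to $|K|$
paths in $B'$ with endpoints in the tree. The images of these paths
under $\Phi_i$ are the values of $\varphi_i$ on $|K|$ fixed elements
of $\Pi'$. The monodromy of the generator pushes each deleted disc
along the corresponding one of these loops, and then applies a fixed
element of $K$. A push along a word in $F$ is the corresponding
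product of pushes along the basis elements. So the monodromy is a
computable word in finitely many mapping classes which do not depend
on $\varphi$.
\end{proof}

\begin{theorem}\label{criterion}
The following are true.
\begin{enumerate}
\item If $\varphi(f(\gamma))=(u,u)$ for some $f\in\Aut_K(\Pi)$, then
$X^\circ(\gamma,\varphi)$, and hence $X(\gamma,\varphi)$, has a
section.
\item If $X(\gamma,\varphi)$ has a section, then $\varphi(\Pi')$
contains a conjugate of $(u,u)$ in $F\times F$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $D$ be a diffeomorphism of $B$ which fixes the base point and
induces $f$. Its based lift $D':B'\to B'$ is $K$-equivariant, since
$f$ induces the identity on $K$. The core of the embedded annulus
$D'(N')$ represents $f(\gamma)\in\pi_1(B')$, and
$\varphi_i(f(\gamma))=u$. After a homotopy of $\Phi_1$ and $\Phi_2$ we
may therefore assume that
\[
\Phi_i(D'(\zeta,r))=\tfrac34\zeta\qquad\text{for all }(\zeta,r)\in N'.
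\]
Define $\sigma:B\to X$ outside the interior of $N$ by sending the
class of $y\in B'$ to the class of $(D'(y),y)$. On
$S^1\times[i-1,i]\subset N$, identified with the same part of $N'$,
let $\sigma$ be the lift of $D'$ to $Y(\Phi_i)$ given by Lemma
\ref{pass}. These definitions agree on the circles $r=0,1,2$. The map
$\sigma$ misses the caps and $p\sigma=D$. So $\sigma D^{-1}$ is a
section of $X^\circ(\gamma,\varphi)$.

\vspace{2mm}
(2) Let $\sigma$ be a section of $X$. Then $\pi\sigma$ is a section of
$Z$. By Lemma \ref{rigid}, the map $\omega\sigma:B\to B$ has nonzero
degree and is an isomorphism on fundamental groups. We use only these
two properties, so we are free to change $\sigma$ by any homotopy.
Choose $\sigma$ smooth and transverse to $\partial Y$, with
$\sigma^{-1}(\partial Y)$ having as few circles as possible.

\begin{Claim}\label{annuli}
Every component of $\sigma^{-1}(Y)$ is an annulus with essential core.
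\end{Claim}

\begin{proof}
On a component $B'\times S^1$ of $\partial Y$, the map
$(p,\omega):X\to B\times B$ is the product of a covering map and an
essential curve. So this component is $\pi_1$-injective in $X$.

Suppose a circle of $\sigma^{-1}(\partial Y)$ bounds a disc in $B$.
Its image is null-homotopic in $X$, hence in $\partial Y$. Since
$\pi_2(X)=0$, we can homotope $\sigma$ on the disc, relative to its
boundary, into $\partial Y$. Then we push the disc off $\partial Y$,
to the side on which the points just outside it are mapped. This
reduces the number of circles, a contradiction.

So all the circles are essential, and each component of
$\sigma^{-1}(Y)$ is $\pi_1$-injective and is not a disc. The
$\pi_1$-injective map $\omega\sigma$ sends it into $N$. Its
fundamental group is therefore cyclic, and it is an annulus.
\end{proof}

\begin{Claim}\label{cross}
There is a component $A$ of $\sigma^{-1}(Y)$ whose boundary circles
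are mapped to different components of $\partial Y$, and wind once
around the factor $S^1$.
\end{Claim}

\begin{proof}
By excision, the degree of $\omega\sigma$ is the sum of the degrees of
the maps $(A,\partial A)\to(N,\partial N)$, where $A$ runs over the
components of $\sigma^{-1}(Y)$. So one of them has degree $n\neq0$.
The image of $[\partial A]$ in $H_1(\partial N)$ is $n[\partial N]$.
Hence the two circles of $\partial A$ go to different circles of
$\partial N$, each with degree $\pm n$. The core of $A$ is not a
proper power in $\Pi$, and the isomorphism $(\omega\sigma)_*$ sends it
to a conjugate of $\gamma^{\pm n}$. So $n=\pm1$.
\end{proof}

Orient the core of $A$ so that the winding number is $+1$. Let
$c\in\Pi'$ represent its image under $A\to Y\to B'$, and let $\ell$ be
a loop in $B'\times S^1$ as in Lemma \ref{test}. Then $\sigma|_A$
shows that the copies of $\ell$ in the two components of $\partial Y$
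are freely homotopic in $Y$.

Fix $i\in\{1,2\}$. Apply the collapse to the testing bundle other than
$Y(\Phi_i)$, and then project $B'\times S^1\times[0,1]$ to
$B'\times S^1$. This retracts $Y$ onto $Y(\Phi_i)$, and it takes the
two copies of $\ell$ to $e_0\ell$ and $e_1\ell$. By Lemma \ref{test},
$\varphi_i(c)$ is conjugate to $u$. This holds for both values of $i$,
so $\varphi(c)$ is conjugate to $(u,u)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Main} and \ref{Quadratic}]
Let $k=d+l+2$ as in Section \ref{products}, and take $\Pi'$ and
$\lambda:\Pi'\to\Lambda$ from Proposition \ref{spell}. The simple
elements form one $\Aut(\Pi)$-orbit, and $\Aut_K(\Pi)$ has finite
index. So the simple elements which lie in $\Pi'$ form finitely many
$\Aut_K(\Pi)$-orbits. Fix representatives $\gamma_1,\dots,\gamma_J$.

For a word $w$ in the generators of $L$, let
$\mu_w:\Lambda\to F\times F$ send a fixed basis to the $k$ elements
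\eqref{generators}, and put $\varphi_w=\mu_w\lambda$. The following
are equivalent:
\begin{enumerate}
\item[(a)] $w=1$ in $L$;
\item[(b)] $X^\circ(\gamma_j,\varphi_w)$ has a section for some $j$;
\item[(c)] $X(\gamma_j,\varphi_w)$ has a section for some $j$.
\end{enumerate}
Suppose (a) holds. By Lemma \ref{Mihailova} there is $e\in\Lambda$
with $\mu_w(e)=(u,u)$. By Proposition \ref{spell}, $e=\lambda(c)$ for
a simple $c\in\Pi'$. Write $c=f(\gamma_j)$ with $f\in\Aut_K(\Pi)$.
Theorem \ref{criterion}(1) gives (b). Clearly (b) implies (c). Since
$\varphi_w(\Pi')=H_w$, Theorem \ref{criterion}(2) and Lemma
\ref{Mihailova} show that (c) implies (a).

The fibers of these bundles do not depend on $w$ or $j$ up to
homeomorphism. By Lemma \ref{computable} their monodromies are
computable from $w$. An algorithm for the Section Problem with fiber
genus $g$ and base genus $h$, run $J$ times, would therefore solve the
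word problem in $L$. This proves Theorem \ref{Main}.

Now take $h=2$. By Section \ref{equation}, the existence of a section
of $X^\circ(\gamma_j,\varphi_w)$ is expressed by a computable equation
of the shape in Theorem \ref{Quadratic} over a fixed free group. For
$X(\gamma_j,\varphi_w)$ it is expressed by such an equation over a
fixed closed surface group. This proves Theorem \ref{Quadratic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Profinite}]
Take $g$ from Theorem \ref{Main}, and use the notation of Section
\ref{equation}. Let $\Gamma_n$ be the intersection of the subgroups of
index at most $n$ in $\Gamma$. It is characteristic of finite index.
So \eqref{split}, written as a twisted equation, descends to the
computable finite group $\Gamma/\Gamma_n$.

Given a bundle, search at the same time for a solution in $\Gamma$ and
for an $n$ such that there is no solution in $\Gamma/\Gamma_n$. By
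Theorem \ref{Main} there is a bundle for which neither search stops.
It has no section, and by compactness its equation has a solution
$(x_i,y_i)$ in $\widehat\Gamma$. Map this solution to $\widehat E$.
The elements $x_i\tilde a_i$ and $y_i\tilde b_i$ of $\widehat E$
satisfy the surface relation and project to $a_i$ and $b_i$. They
define a homomorphism $\Pi\to\widehat E$, whose continuous extension
to $\widehat\Pi$ splits $\widehat E\to\widehat\Pi$.
\end{proof}

\end{document}
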